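\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{The Sharp Upper Bound for the Weil-Petersson Curvature of Teichm\"uller Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The hyperbolic structures on a surface form a space with a geometry of its own, and much of that geometry is decided by what happens when closed geodesics on the surface become short.

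Let $\Sigma$ be a complete hyperbolic surface of genus $g$ with $n$ cusps, where $3g-3+n>1$, and let $\sys(\Sigma)$ be the length of its shortest closed geodesic. The tangent space to Teichm\"uller space $\mathcal T_{g,n}$ at $\Sigma$ consists of the harmonic Beltrami differentials. We put $\langle\mu,\nu\rangle=\int_\Sigma\mu\bar\nu\,dA$ and normalize the Weil-Petersson metric to be $\re\langle\cdot,\cdot\rangle$.

The sectional curvature $K$ of this metric is negative (\cite{T}, \cite{Wp86}), but it is bounded away from neither $0$ nor $-\infty$ (\cite{H05}, \cite{H}). Huang \cite{H} stated the bounds $-(Cl)^{-1}\le K\le -Cl$, with $l=\sys(\Sigma)$. The first has the right order, and Wolpert \cite{Wp12} found its sharp form $K\ge-(3+\epsilon)/(\pi l)-c_{g,n,\epsilon}$. The second was withdrawn, as recorded in \cite{Wp12}, where finding a precise upper bound in terms of the systole is posed as an open question. The best upper bound we know of is Wolpert's $K\le -C\sigma^7$ \cite{Wp19}, where $\sigma$ is the product of the lengths of the short geodesics. For closed surfaces this gives $K\le-Cl^{21g-21}$. Wolpert expected the optimal power of $\sigma$ to be three.

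Our main result answers the question of \cite{Wp12}, with the exact exponent and the exact constant. Set
\[
\chi=2g-2+n,\qquad m=\min\{2g-2+n,\ 3g-4+n\},\qquad \kappa=\frac{7\zeta(3)}{8\pi^4}.
\]

\begin{theorem}\label{main}
There is $c=c(g,n)>0$ such that $K\le-c\,\sys(\Sigma)^{3m-1}$ on $\mathcal T_{g,n}$. Moreover, as $l\to0$, the supremum of $K$ over all tangent planes at all surfaces with $\sys(\Sigma)\ge l$ is
\[
-(1+o(1))\,\frac{9}{2\pi}\,2^g\kappa^m\,l^{3m-1}.
\]
In particular, the optimal exponent for closed surfaces is $6g-7$.
\end{theorem}

Since $3m-1\ge2$, a linear upper bound fails for every $(g,n)$. Next we confirm Wolpert's expectation, with control of the dependence on the topology. Let $\sigma$ be the product of the lengths of the primitive closed geodesics shorter than $1$, an empty product being $1$.

\begin{theorem}\label{uniform}
There is an absolute constant $c>0$ such that, with $l=\min\{\sys(\Sigma),1\}$,
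\[
K\le-c^{\chi}\max\{\sigma^3,\ l^{3\chi-1}\}.
\]
\end{theorem}

For $g\ge2$ we have $m=\chi$, and Theorem \ref{main} shows that an exponentially small factor is unavoidable here.

We also determine the order of the curvature of every tangent plane. By Bers' theorem, there is $B=B(g,n)$ such that each $\Sigma$ has a pants decomposition $\PP$ by geodesics of lengths $l_\alpha\le B$. For $\alpha,\beta\in\PP$, let $d(\alpha,\beta)$ be their distance in $\Sigma$, and put
\[
w_{\alpha\beta}=\frac{e^{-\frac32d(\alpha,\beta)}}{\sqrt{l_\alpha l_\beta}},\qquad
\lambda_\alpha=\sqrt{\frac{\pi}{2l_\alpha}}\,\grad l_\alpha,\qquad
\mu_\alpha=\langle\mu,\lambda_\alpha\rangle .
\]
Unless stated otherwise, the constants in $\lesssim$, $\gtrsim$ and $\asymp$ depend only on $g$, $n$ and $B$.

\begin{theorem}\label{planes}
For every orthonormal pair of tangent vectors $\mu,\nu$ at $\Sigma$,
\[
-K(\mu,\nu)\asymp\sum_{\alpha\ne\beta}w_{\alpha\beta}\,|\mu_\alpha\nu_\beta-\nu_\alpha\mu_\beta|^2
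+\sum_\alpha\frac{\big(\im\mu_\alpha\bar\nu_\alpha\big)^2}{l_\alpha}.
\]
\end{theorem}

\begin{cor}\label{sup}
The largest sectional curvature at $\Sigma$ is comparable to $-\min_{\alpha\ne\beta}w_{\alpha\beta}$. The smallest $r$ for which a bound $K\le-c\sigma^r$ holds on $\mathcal T_{g,n}$ is $3$ if $3g-3+n\ge3$, and $1$ if $3g-3+n=2$.
\end{cor}

Several ideas come from earlier work. Wolpert \cite{Wp19} found that the Green's function in the curvature formula loses a factor $l^3$ across a collar and a factor $l$ across a half collar. He proved the resulting lower bound for it, and examined three families of planes. The frame $\{\lambda_\alpha\}$ and its expansion in collars are also his (\cite{Wp08}, \cite{Wp12}). Double integrals against the Green's function were used by Wu \cite{Wu} to show that the curvature operator is nonpositive, and Lemma \ref{squares} is an identity of that kind. Products of scattering constants along shortest chains of necks, as in \S5.2, occur in the work of Melrose and Zhu \cite{MZ} on degenerating Eisenstein series. Our orthogeodesic sums are of the type found in Riera's formula \cite{R} and estimated by Bridgeman and Bromberg \cite{BB}.

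Section 2 contains background and the form of the curvature formula that we use. In Section 3 we solve a model problem on cylinders and construct a global supersolution from it. Theorem \ref{uniform} is proved in \S4.1, and Theorem \ref{planes} and its corollary in \S4.2 and \S4.3. In Section 5 we pinch a whole pants decomposition, compute the leading term of the largest curvature, and deduce Theorem \ref{main}.

\section{Green's Function and Teichm\"uller Space}

\subsection{Collars and Tangent Vectors}

We refer to \cite{Bu} for the hyperbolic geometry used here. Let $\gamma$ be a simple closed geodesic with $l_\gamma\le B$. Its annular cover has metric $d\rho^2+\cosh^2\!\rho\,ds^2$, with $s\in\mathbb R/l_\gamma\mathbb Z$. Write $C_\gamma(R)=\{|\rho|\le R\}$, and define the collar
\[
C_\gamma=C_\gamma(W_\gamma),\qquad \sinh W_\gamma=\frac1{2\sinh(l_\gamma/2)}.
\]
Collars of disjoint geodesics are embedded and disjoint. We have $W_\gamma\gtrsim1$ and $e^{W_\gamma}\asymp1/l_\gamma$, and the circles $\rho=\mathrm{const}$ in $C_\gamma$ have bounded length. As $l_\gamma\to0$, we have $l_\gamma e^{W_\gamma}\to2$, and the length of each boundary circle tends to $1$.

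Let $\Sigma_0$ be the complement in $\Sigma$ of the cusp neighborhoods bounded by horocycles of length $1$. Remove from $\Sigma_0$ either the collars of the curves of $\PP$, or the collars of all primitive geodesics shorter than $1$. We call the remaining components \emph{cores}. The injectivity radius is bounded below on them. Comparing areas, a core of Euler characteristic $-j$ therefore has diameter at most $Cj$. The constant $C$ depends on $B$ in the first case and is absolute in the second.

The dual graph of $\PP$ has a vertex for each of the $\chi$ pairs of pants and an edge for each of the $3g-3+n$ curves. Orienting an edge means coorienting the curve. A \emph{chain of length $p$} from $\alpha$ to $\beta$ is a sequence of oriented edges $\vec\gamma_0,\dots,\vec\gamma_p$, each ending where the next begins, with $\gamma_0=\alpha$ and $\gamma_p=\beta$. It traverses $p$ pairs of pants.

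A path from $\alpha$ to $\beta\neq\alpha$ crosses half of $C_\alpha$, half of $C_\beta$, and the collars of the intermediate curves of some chain. Since cores have bounded diameter, $e^{-d(\alpha,\beta)}\asymp l_\alpha l_\beta\max\prod_{0<i<p}l_{\gamma_i}^2$, where the maximum is over chains that traverse no pair of pants twice. Hence
\begin{equation}\label{w}
w_{\alpha\beta}\asymp l_\alpha l_\beta\max\prod_{0<i<p}l_{\gamma_i}^3\lesssim1\quad(\alpha\ne\beta),\qquad w_{\alpha\alpha}=\frac1{l_\alpha}.
\end{equation}

If a lift of $\gamma$ is the imaginary axis, put $\omega_\gamma=\overline{(dz/z)^2}\,(\im z)^2/|dz|^2$, so that $|\omega_\gamma|=\sech^2\rho$. Gardiner's formula (see \cite{Wp08}) says that $\grad l_\gamma$ is $2/\pi$ times the sum of these differentials over all lifts of $\gamma$. For harmonic $\mu$, the function $\mu/\omega_\gamma$ is antiholomorphic on the annular cover. Its mean $[\mu]_\gamma$ over a circle $\rho=\mathrm{const}$ is thus independent of $\rho$. Unfolding, and using $\int_{\mathbb R}\sech^3=\pi/2$, gives $\langle\mu,\grad l_\gamma\rangle=l_\gamma[\mu]_\gamma$. That is,
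\begin{equation}\label{mode}
\mu_\gamma=\sqrt{\pi l_\gamma/2}\;[\mu]_\gamma .
\end{equation}
We use Wolpert's comparison \cite[Theorem 4.3]{Wp08}: if all curves of $\PP$ have length at most $B$, then
\begin{equation}\label{frame}
\|\mu\|^2\asymp\sum_{\alpha\in\PP}|\mu_\alpha|^2 .
\end{equation}

\subsection{The Curvature Formula}

Write $\Sigma=\mathbb H/\Gamma$. The operator $D=-2(\Delta-2)^{-1}$ is positive and self-adjoint, with kernel (see \cite{Fay})
\[
G(x,y)=\sum_{h\in\Gamma}G_0(d(x,hy)),\qquad G_0(t)=\frac1\pi\Big(\cosh t\,\log\coth\frac t2-1\Big).
\]
The function $G_0$ is positive and decreasing, and $G_0'/G_0$ is bounded on $[\epsilon,\infty)$ for each $\epsilon>0$. So $\log G$ is uniformly Lipschitz where $d(x,y)\ge\epsilon$.

We call $u$ a \emph{solution} if $(2-\Delta)u=0$, and a \emph{supersolution} if $(2-\Delta)u\ge0$ as a distribution. A supersolution in $H^1(\Sigma)$ is nonnegative, as one sees by testing against its negative part.

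Put $(f,h)=\int Df\,\bar h\,dA$. We need two inequalities:
\begin{align}
\Big(\int fb\,dA\Big)^2&\le(b,b)\int\big(f^2+\tfrac12|\nabla f|^2\big)dA&&\text{for real } f\in H^1,\ b\in L^2,\label{dual}\\
(\phi,\phi)&\le(f,h)&&\text{if } f,h\ge0,\ |\phi|^2\le fh.\label{amgm}
\end{align}
The first is the Cauchy-Schwarz inequality for $D^{-1}=1-\Delta/2$. The second follows from $2|\phi(x)\phi(y)|\le f(x)h(y)+h(x)f(y)$.

Let $\mu\bar\nu=a+ib$ with $a,b$ real, and let $|\mu\wedge\nu|^2=\|\mu\|^2\|\nu\|^2-(\re\langle\mu,\nu\rangle)^2$. In our normalization, the formula of Tromba and Wolpert (\cite{T}, \cite[\S4]{Wp86}; see also \cite{Wp19}) reads
\begin{equation}\label{TW}
-K(\mu,\nu)\,|\mu\wedge\nu|^2=(|\mu|^2,|\nu|^2)-(a,a)+3(b,b).
\end{equation}

\begin{lem}\label{squares}
Let $F(x,y)=\mu(x)\nu(y)-\nu(x)\mu(y)$. Then
\[
-K(\mu,\nu)\,|\mu\wedge\nu|^2=\frac12\iint G\,|F|^2\,dA\,dA+4(b,b).
\]
\end{lem}
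\begin{proof}
Expanding $|F|^2$ shows that the first term on the right equals $(|\mu|^2,|\nu|^2)-(a,a)-(b,b)$.
\end{proof}

For a weight $f\ge0$, put $\langle\mu,\nu\rangle_f=\int f\mu\bar\nu\,dA$. The same expansion gives
\begin{equation}\label{lagrange}
\frac12\iint f(x)f(y)|F|^2=\|\mu\|_f^2\|\nu\|_f^2-|\langle\mu,\nu\rangle_f|^2 .
\end{equation}
We will repeatedly use that a Gram determinant, real or Hermitian, is monotone in the underlying nonnegative form. Finally, if $\mu,\nu$ are orthonormal, then $\langle\mu,\nu\rangle=i\theta$ with $\theta$ real, and (\ref{dual}) with $f=1$ gives
\begin{equation}\label{theta}
(b,b)\ge\frac{\theta^2}{2\pi\chi}.
\end{equation}

\section{Potentials of Closed Geodesics}

For $\alpha,\beta\in\PP$, define
\[
U_\alpha(x)=\frac1{l_\alpha}\int_\alpha G(x,y)\,ds(y),\qquad G_{\alpha\beta}=\frac1{l_\beta}\int_\beta U_\alpha\,ds .
\]
Thus $U_\alpha\in H^1(\Sigma)$ and $(2-\Delta)U_\alpha=2l_\alpha^{-1}\delta_\alpha$, where $\delta_\alpha$ is arclength on $\alpha$. In this section we estimate these quantities and use them to control $\lambda_\alpha$.

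\subsection{Solutions on Cylinders}

Rotationally symmetric solutions satisfy $(u'\cosh\rho)'=2u\cosh\rho$. One of them is
\[
k(\rho)=1-\sinh\rho\,\arccot(\sinh\rho),\qquad \arccot\in(0,\pi),
\]
which also appears in \cite{H} and \cite{Wp08}. We have $k(0)=1$, $k'(0)=-\pi/2$ and $k(-\rho)=k(\rho)+\pi\sinh\rho$. For $\rho>0$,
\begin{equation}\label{k}
k(\rho)=\int_0^1\frac{t^2\,dt}{t^2+\sinh^2\rho},\qquad\text{so}\qquad \tfrac13\sech^2\rho\le k(\rho)\le\sech^2\rho ,
\end{equation}
and $3k(\rho)\sinh^2\rho\to1$ as $\rho\to\infty$. Integrating the equation from $\rho$ to $\infty$ shows that $-k'\asymp k$ on $\mathbb R$. In particular, $k(W_\gamma)\asymp l_\gamma^2$ and $k(-W_\gamma)\asymp l_\gamma^{-1}$.

The integral of $G_0$ along a line in $\mathbb H$ is $\frac2\pi k(|\rho|)$, as one sees by matching the jump of the derivative across the line. Therefore
\begin{equation}\label{series}
U_\alpha(x)=\frac2{\pi l_\alpha}\sum_{\tilde\alpha}k(d(x,\tilde\alpha)),
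\end{equation}
summed over the lifts of $\alpha$. The logarithm of this sum, or of any nonempty part of it, is Lipschitz with an absolute constant.

\begin{lem}\label{cross}
Let $u$ be a positive supersolution on $\Sigma$ with $|\nabla\log u|\le C$. Then $u(y)\gtrsim l_\gamma^3u(x)$ for all $x,y\in C_\gamma$. If $x\in\partial C_\gamma$ and $y$ lies in the same closed half of $C_\gamma$, then $u(y)\gtrsim l_\gamma u(x)$. The constants depend only on $B$ and $C$.
\end{lem}
\begin{proof}
Lift $u$ to the annular cover and let $\bar u(\rho)$ be its mean over circles. Then $\bar u$ is a positive supersolution on $\mathbb R$, and $u\asymp\bar u$ on $C_\gamma$. Since $k\to0$ at $+\infty$, the maximum principle gives $\bar u(\rho)\ge\bar u(\rho_0)k(\rho)/k(\rho_0)$ for $\rho\ge\rho_0$. We may choose the sign of $\rho$ so that $\rho(y)\ge\rho(x)$. Now use $k(W_\gamma)/k(-W_\gamma)\asymp l_\gamma^3$ and $k(0)/k(-W_\gamma)\asymp l_\gamma$.
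\end{proof}

\subsection{Construction of a Supersolution}

\begin{pro}\label{green}
For all $\alpha,\beta\in\PP$ we have $G_{\alpha\beta}\asymp w_{\alpha\beta}$. Moreover,
\begin{equation}\label{U}
U_\alpha\lesssim l_\alpha\ \text{ off } C_\alpha,\qquad 0\le U_\alpha-\frac{2}{\pi l_\alpha}k(|\rho|)\lesssim l_\alpha\ \text{ on } C_\alpha .
\end{equation}
\end{pro}
\begin{proof}
By (\ref{series}), $U_\alpha\gtrsim l_\alpha$ on $\partial C_\alpha$. Follow a chain from $\alpha$ to $\beta\ne\alpha$, using the Lipschitz bound on the cores and Lemma \ref{cross} on the collars. By (\ref{w}), this gives $G_{\alpha\beta}\gtrsim w_{\alpha\beta}$.

For the upper bound, write $W=W_\gamma$ and put
\[
N_\gamma(\rho)=k(\rho)+\eta\,k(-\rho),\qquad \eta=k'(W)/k'(-W)\asymp l_\gamma^3 .
\]
This is a positive solution with $N_\gamma'(W)=0$, so it decreases on $[-W,W]$. Also
\[
N_\gamma(-W)\asymp l_\gamma^{-1},\quad N_\gamma(0)\asymp1,\quad N_\gamma(W)\asymp l_\gamma^2,\quad -N_\gamma'(0)=2\int_0^WN_\gamma\cosh\rho\,d\rho\gtrsim1 .
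\]
Let $t_\gamma=N_\gamma(W)/N_\gamma(-W)$, so that $t_\gamma<1$ and $t_\gamma\asymp l_\gamma^3$. For a pair of pants $P$, let $h_P\le1$ be the maximum of $\prod t_\gamma$ over all walks in the dual graph from an endpoint of $\alpha$ to $P$. If $\gamma$ joins $P$ to $P'$, then $h_P\ge t_\gamma h_{P'}$ and $h_{P'}\ge t_\gamma h_P$.

Define a continuous function $\Phi\in H^1(\Sigma)$ as follows. On the part of $P$ outside the collars, including its cusps, $\Phi=h_P$. On $C_\alpha$, $\Phi=N_\alpha(|\rho|)/N_\alpha(W_\alpha)$. On any other collar $C_\gamma$, with $P$ at $\rho=-W$ and $P'$ at $\rho=W$,
\[
\Phi=\frac{uN_\gamma(\rho)+vN_\gamma(-\rho)}{N_\gamma(-W)},\qquad u+t_\gamma v=h_P,\quad t_\gamma u+v=h_{P'} .
\]
The inequalities between $h_P$ and $h_{P'}$ say exactly that $u,v\ge0$. Hence at both ends of $C_\gamma$ the derivative of $\Phi$ pointing into the collar is nonpositive. At the ends of $C_\alpha$ it is zero. Positive constants are supersolutions, so
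\[
(2-\Delta)\Phi\ge\frac{2|N_\alpha'(0)|}{N_\alpha(W_\alpha)}\,\delta_\alpha\gtrsim l_\alpha^{-2}\delta_\alpha .
\]
The maximum principle now gives $U_\alpha\lesssim l_\alpha\Phi$.

On $\beta\ne\alpha$ we have $\Phi\lesssim l_\beta\max\{h_P,h_{P'}\}$, where $P,P'$ are the endpoints of $\beta$. The maximum defining $h_P$ is attained on a simple path, so (\ref{w}) gives $G_{\alpha\beta}\lesssim w_{\alpha\beta}$. Off $C_\alpha$ we have $\Phi\le1$, which is the first part of (\ref{U}). The difference in the second part is nonnegative by (\ref{series}). It is a solution on $C_\alpha$ and is $O(l_\alpha)$ on the boundary, hence everywhere. Finally, (\ref{U}) gives $G_{\alpha\alpha}\asymp1/l_\alpha$.
\end{proof}

\subsection{Estimates of Gradients}

Compare Gardiner's series with (\ref{series}) term by term, using (\ref{k}). Together with (\ref{U}), this gives
\begin{equation}\label{grad}
|\lambda_\alpha|\lesssim\sqrt{l_\alpha}\,U_\alpha\ \text{ on }\Sigma,\qquad \Big|\grad l_\alpha-\frac2\pi\omega_\alpha\Big|\lesssim l_\alpha^2\ \text{ on }C_\alpha .
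\end{equation}
By (\ref{mode}) and Proposition \ref{green}, it follows that
\begin{equation}\label{gram}
|\langle\lambda_\alpha,\lambda_\beta\rangle|\lesssim\tau_{\alpha\beta}:=e^{-\frac32d(\alpha,\beta)},\qquad \langle\lambda_\alpha,\lambda_\alpha\rangle=1+O(l_\alpha^2).
\end{equation}

\begin{lem}\label{tail}
For every $M>0$ we have $D\big(U_\alpha^2\,1_{\{U_\alpha\le M\}}\big)\le4MU_\alpha$. Consequently,
\begin{equation}\label{quartic}
D|\lambda_\alpha|^2\lesssim U_\alpha,\qquad (|\lambda_\alpha|^2,|\lambda_\beta|^2)\lesssim\int U_\alpha|\lambda_\beta|^2\,dA\lesssim G_{\alpha\beta}.
\end{equation}
\end{lem}
\begin{proof}
Write $U=U_\alpha$. The function $\psi(t)=Mt/(M+t)$ is increasing and concave, and $U$ is a supersolution. So
\[
(2-\Delta)\psi(U)\ge2\big(\psi(U)-U\psi'(U)\big)=\frac{2MU^2}{(M+U)^2}\ge\frac{2U^2}{4M}\,1_{\{U\le M\}} .
\]
The maximum principle and $\psi(U)\le U$ give the first claim. Taking $M=\sup U\lesssim1/l_\alpha$ and using (\ref{grad}) gives $D|\lambda_\alpha|^2\lesssim U_\alpha$. Finally, $\int U_\alpha|\lambda_\beta|^2$ is the mean over $\alpha$ of $D|\lambda_\beta|^2$, and $D|\lambda_\beta|^2\lesssim U_\beta$.
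\end{proof}

\section{Asymptotic Flatness I: Arbitrary Tangent Planes}

\subsection{Proof of Theorem \ref{uniform}}

In this subsection all constants are absolute, and the collars are those of the geodesics shorter than $1$. There are at most $\chi$ cores, of total diameter $O(\chi)$, and at most $3\chi/2$ collars. We first show that
\begin{equation}\label{minG}
G\ge c^\chi\max\{\sigma^3,l^{3\chi-1}\}\quad\text{on }\Sigma_0\times\Sigma_0 .
\end{equation}
This is a quantitative form of Wolpert's bound for $G$ in \cite{Wp19}.

Let $\tilde G\le G$ be the series obtained by replacing $G_0$ with $\min\{G_0,G_0(1)\}$. It is symmetric, and $\tilde G(x,x)\ge G_0(1)$. In each variable it is a supersolution whose logarithm is Lipschitz with an absolute constant. Join $x$ to $y$ by a sequence of distinct cores and collars. Along this sequence $\tilde G(x,\cdot)$ loses a total factor $e^{-O(\chi)}$ on the cores, and by Lemma \ref{cross} a factor $cl_\gamma^3$ on each collar. This gives the bound with $\sigma^3$.

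For the other bound, if $x$ or $y$ lies in a collar, move it to the nearest boundary point. By Lemma \ref{cross} this costs a factor $cl$ for each point. The new points lie in cores, and can be joined across at most $\chi-1$ collars. Since $2+3(\chi-1)=3\chi-1$, this proves (\ref{minG}).

Each cusp has a neighborhood $\{\im z>\frac12\}/\mathbb Z$, and these are disjoint. There, $|\mu|^2dA$ has density $(\im z)^2|\sum_{j\ge1}a_je^{2\pi ijz}|^2$. By Parseval's identity, the mass in $\{\im z>1\}$ is at most $4e^{-2\pi}$ times the mass in $\{\im z>\frac12\}$. So $\int_{\Sigma_0}|\mu|^2\ge\frac12\|\mu\|^2$ for every harmonic $\mu$.

Let $\mu,\nu$ be orthonormal, with $\langle\mu,\nu\rangle=i\theta$. Lemma \ref{squares}, (\ref{lagrange}) with $f=1_{\Sigma_0}$, and (\ref{theta}) give
\[
-K(\mu,\nu)\ge\frac{1-\theta^2}4\inf_{\Sigma_0\times\Sigma_0}G+\frac{2\theta^2}{\pi\chi}.
\]
The theorem now follows from (\ref{minG}), after decreasing $c$. \qed

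\subsection{Curvature Bounded Away from Zero}

Put $X_{\alpha\beta}=\mu_\alpha\nu_\beta-\nu_\alpha\mu_\beta$ and $Y_\alpha=\im\mu_\alpha\bar\nu_\alpha$. We show that, for an orthonormal pair, $-K$ dominates each term on the right side of Theorem \ref{planes}.

Let $\alpha\ne\beta$. On each torus $\{\rho,\rho'\text{ fixed}\}$ in $C_\alpha\times C_\beta$, the mean of $F/(\omega_\alpha\omega_\beta)$ is $2X_{\alpha\beta}/(\pi\sqrt{l_\alpha l_\beta})$, by (\ref{mode}). So for $R\le W_\alpha,W_\beta$ and any weight $H(\rho,\rho')\ge0$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{torus}
\iint_{C_\alpha(R)\times C_\beta(R)}H|F|^2\ge\frac4{\pi^2}|X_{\alpha\beta}|^2\int_{-R}^R\!\int_{-R}^RH\sech^3\!\rho\,\sech^3\!\rho'\,d\rho\,d\rho' .
\end{equation}
Fix $R_0=R_0(B)>0$ with $2R_0\le W_\gamma$ for all $\gamma\in\PP$. The sets $C_\alpha(R_0)$ and $C_\beta(R_0)$ have bounded diameter and are at least $2R_0$ apart. Hence $G\asymp G_{\alpha\beta}\asymp w_{\alpha\beta}$ on their product. Lemma \ref{squares} and (\ref{torus}) give $-K\gtrsim w_{\alpha\beta}|X_{\alpha\beta}|^2$.

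For the diagonal terms, let $f=\max\{0,1-|\rho|/R_0\}$ on $C_\alpha$, extended by zero. For $x,y\in C_\alpha(R_0)$, the translates along $\alpha$ contribute $\gtrsim1/l_\alpha$ terms of size $\gtrsim1$ to the series for $G(x,y)$. So $G(x,y)\gtrsim f(x)f(y)/l_\alpha$. Also $\int(f^2+|\nabla f|^2)\lesssim l_\alpha$. Lemma \ref{squares}, (\ref{lagrange}) and (\ref{dual}) then give
\[
-l_\alpha K\gtrsim\|\mu\|_f^2\|\nu\|_f^2-|\langle\mu,\nu\rangle_f|^2+(\im\langle\mu,\nu\rangle_f)^2 .
\]
The right side is the real Gram determinant of $\mu,\nu$ for the form $\|\cdot\|_f^2$. By (\ref{mode}) and the Cauchy-Schwarz inequality on circles, this form dominates a fixed multiple of the form $\mu\mapsto|\mu_\alpha|^2$. The real Gram determinant of the latter is $Y_\alpha^2$. Thus $-K\gtrsim Y_\alpha^2/l_\alpha$.

\subsection{Proof of Theorem \ref{planes} and Corollary \ref{sup}}

\begin{proof}[Proof of Theorem \ref{planes}]
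It remains to bound $-K$ from above. Let $\Lambda=(\langle\lambda_\alpha,\lambda_\beta\rangle)$. By (\ref{frame}), its eigenvalues are comparable to $1$. So $\Lambda^{-1}$ is a polynomial in $\Lambda$ of bounded degree with bounded coefficients. The curves of $\PP$ have bounded length, so the triangle inequality gives $\tau_{\alpha\gamma}\tau_{\gamma\beta}\lesssim\tau_{\alpha\beta}$. With (\ref{gram}), this yields $|(\Lambda^{-1})_{\alpha\beta}|\lesssim\tau_{\alpha\beta}$.

Let $\xi_\alpha=\sum_\gamma(\Lambda^{-1})_{\alpha\gamma}\lambda_\gamma$ be the dual basis, so that $\mu=\sum\mu_\alpha\xi_\alpha$. By (\ref{w}),
\[
\tau_{\alpha\gamma}/\sqrt{l_\gamma}=\sqrt{l_\alpha}\,w_{\alpha\gamma}\lesssim1/\sqrt{l_\alpha}\quad\text{for all }\alpha,\gamma\in\PP.
\]
Therefore (\ref{quartic}) gives, for all $\alpha,\beta$,
\begin{equation}\label{xi}
(|\xi_\alpha|^2,|\xi_\beta|^2)\lesssim\sum_{\gamma,\gamma'}\frac{\tau_{\alpha\gamma}^2\tau_{\gamma\gamma'}\tau_{\gamma'\beta}^2}{\sqrt{l_\gamma l_{\gamma'}}}
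\lesssim\tau_{\alpha\beta}\sum_{\gamma,\gamma'}\frac{\tau_{\alpha\gamma}}{\sqrt{l_\gamma}}\,\frac{\tau_{\beta\gamma'}}{\sqrt{l_{\gamma'}}}\lesssim w_{\alpha\beta}.
\end{equation}
Since $F(x,y)=\sum_{\alpha\ne\beta}X_{\alpha\beta}\xi_\alpha(x)\xi_\beta(y)$, we obtain
\[
\iint G|F|^2\lesssim\sum_{\alpha\ne\beta}w_{\alpha\beta}|X_{\alpha\beta}|^2 .
\]

Next, $2ib=\sum_{\alpha,\beta}Z_{\alpha\beta}\xi_\alpha\bar\xi_\beta$, where $Z_{\alpha\beta}=\mu_\alpha\bar\nu_\beta-\nu_\alpha\bar\mu_\beta$. Expanding shows that $|Z_{\alpha\beta}|^2=|X_{\alpha\beta}|^2+4Y_\alpha Y_\beta$. By (\ref{amgm}) and (\ref{xi}),
\[
(b,b)\lesssim\sum_{\alpha,\beta}w_{\alpha\beta}|Z_{\alpha\beta}|^2\lesssim\sum_{\alpha\ne\beta}w_{\alpha\beta}|X_{\alpha\beta}|^2+\sum_\alpha\frac{Y_\alpha^2}{l_\alpha},
\]
where the last step uses $w_{\alpha\beta}\le(l_\alpha l_\beta)^{-1/2}$. Lemma \ref{squares} completes the proof.
\end{proof}

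\begin{proof}[Proof of Corollary \ref{sup}]
The real Gram determinant of the coordinate vectors $(\mu_\alpha)$ and $(\nu_\alpha)$ is $\frac12\sum_{\alpha\ne\beta}|X_{\alpha\beta}|^2+(\sum Y_\alpha)^2$. By (\ref{frame}), it is comparable to $1$ for an orthonormal pair. Since $w_{\alpha\beta}\lesssim1\lesssim1/l_\gamma$ for $\alpha\neq\beta$, Theorem \ref{planes} gives $-K\gtrsim\min_{\alpha\ne\beta}w_{\alpha\beta}$. It also shows that the plane spanned by $\xi_\alpha$ and $\xi_\beta$ has $-K\asymp w_{\alpha\beta}$.

By the collar lemma, all sufficiently short primitive geodesics belong to $\PP$, so $\sigma\asymp\prod_{\gamma\in\PP}l_\gamma$. If $3g-3+n=2$, the two curves share a pair of pants, and $w_{\alpha\beta}\asymp\sigma$. If $3g-3+n\ge3$, some curve $\gamma$ separates $\Sigma$ into two pieces neither of which is a pair of pants. Pinch $\gamma$ while keeping the other lengths of a pants decomposition fixed. For $\alpha$ and $\beta$ on opposite sides of $\gamma$, we get $w_{\alpha\beta}\asymp l_\gamma^3\asymp\sigma^3$. So the exponent $3$ of Theorem \ref{uniform} cannot be lowered.
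\end{proof}

\begin{rem}
If $\alpha\neq\beta$ are short and bound a common pair of pants, the plane spanned by $\lambda_\alpha$ and $\lambda_\beta$ has $-K\gtrsim l_\alpha l_\beta$. This is consistent with the tensor estimate in \cite{Wp12}. It shows that the bound $O(\epsilon^4)$ for $l_\alpha,l_\beta\le\epsilon$, stated in the introduction of the arXiv version of that paper, should read $O(\epsilon^2)$.
\end{rem}

\section{Asymptotic Flatness II: All Curves Pinching}

\subsection{The Flattest Planes}

\begin{pro}\label{flattest}
As $\max_{\gamma\in\PP}l_\gamma\to0$, the largest sectional curvature at $\Sigma$ equals $-(\frac94+o(1))\min_{\alpha\ne\beta}G_{\alpha\beta}$.
\end{pro}
\begin{proof}
Fix $R$ and let $\alpha\ne\beta$. Let $\bar G(\rho,\rho')$ be the mean of $G$ over the tori in $C_\alpha(R)\times C_\beta(R)$. The lengths of the circles tend to zero, so $G=(1+o(1))\bar G$ there. The function $\bar G$ is a solution in each variable. Its part that is even in both variables is therefore $G_{\alpha\beta}E(\rho)E(\rho')$, where $E(\rho)=1+\sinh\rho\arctan(\sinh\rho)$ is the even solution with $E(0)=1$. Hence
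\begin{equation}\label{J}
\frac4{\pi^2}\int_{-R}^R\!\int_{-R}^R\bar G\sech^3\!\rho\,\sech^3\!\rho'\,d\rho\,d\rho'=J_R^2\,G_{\alpha\beta},\qquad J_R=\frac2\pi\int_{-R}^RE\sech^3\!\rho\,d\rho .
\end{equation}
The substitution $\sinh\rho=\tan t$ gives
\[
\lim_{R\to\infty}J_R=\frac2\pi\int_{-\pi/2}^{\pi/2}(\cos^2t+t\sin t\cos t)\,dt=\frac32 .
\]

Let $\mu,\nu$ be orthonormal, with $\langle\mu,\nu\rangle=i\theta$. By (\ref{gram}), $\Lambda$ tends to the identity, so $\frac12\sum_{\alpha\ne\beta}|X_{\alpha\beta}|^2=(1+o(1))(1-\theta^2)$ uniformly in $\mu,\nu$. The products $C_\alpha(R)\times C_\beta(R)$ are disjoint. Lemma \ref{squares}, (\ref{torus}), (\ref{J}) and (\ref{theta}) therefore give
\[
-K(\mu,\nu)\ge(1-o(1))\,J_R^2\,(1-\theta^2)\min_{\alpha\ne\beta}G_{\alpha\beta}+\frac{2\theta^2}{\pi\chi}.
\]
Since $\min G_{\alpha\beta}\to0$ and $R$ is arbitrary, this proves one inequality.

For the other, take $\mu=\lambda_\alpha$ and $\nu=\lambda_\beta$, so that $|\mu\wedge\nu|\to1$. Write $|\lambda_\alpha|^2=f_\alpha+r_\alpha$, where $f_\alpha$ is the restriction to $C_\alpha(R)$, and do the same for $\beta$. By (\ref{grad}), $f_\alpha=(1+o(1))\frac2{\pi l_\alpha}\sech^4\rho$ on $C_\alpha(R)$. So (\ref{J}) gives
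\[
(f_\alpha,f_\beta)=(1+o(1))J_R^2G_{\alpha\beta}.
\]
Put $\epsilon=e^{-2R}+\max l_\gamma^2$. By (\ref{U}), $U_\alpha\lesssim\epsilon/l_\alpha$ off $C_\alpha(R)$, with a constant independent of $R$. Lemma \ref{tail} and (\ref{grad}) then give $Dr_\alpha\lesssim\epsilon U_\alpha$. By (\ref{quartic}) and symmetry,
\[
(r_\alpha,|\lambda_\beta|^2)+(|\lambda_\alpha|^2,r_\beta)\lesssim\epsilon\,G_{\alpha\beta}.
\]
Since $f_\alpha f_\beta=0$, we have $|b|\le\sqrt{r_\alpha}\,|\lambda_\beta|+|\lambda_\alpha|\sqrt{r_\beta}$. Thus $(b,b)\lesssim\epsilon G_{\alpha\beta}$ by (\ref{amgm}). Now (\ref{TW}) gives
\[
-K(\lambda_\alpha,\lambda_\beta)\le\big(J_R^2+O(\epsilon)+o(1)\big)G_{\alpha\beta},
\]
and we let $R\to\infty$.
\end{proof}

\subsection{Crossing a Pair of Pants}

Let $p(\alpha,\beta)$ be the least length of a chain from $\alpha$ to $\beta$, with $p(\alpha,\alpha)=0$.

\begin{pro}\label{transfer}
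Consider a sequence of surfaces with a fixed dual graph, along which $l_\gamma\asymp l\to0$ for all $\gamma\in\PP$. For $\alpha\ne\beta$ and $p=p(\alpha,\beta)$,
\[
G_{\alpha\beta}=(1+o(1))\,\frac2\pi\,\kappa^p\,l_\alpha l_\beta\sum\prod_{0<i<p}l_{\gamma_i}^3 ,
\]
where the sum is over the chains of length $p$ from $\alpha$ to $\beta$.
\end{pro}
\begin{proof}
\emph{A recursion.} Let $\vec\gamma$ be an oriented edge and $\tilde\gamma$ a lift of $\gamma$, with the induced coorientation. Let $V$ be the part of the series (\ref{series}) coming from the lifts of $\alpha$ that equal $\tilde\gamma$ or lie behind it. It is bounded and invariant under the stabilizer of $\tilde\gamma$. Let $A(\vec\gamma)$ be its mean over $\gamma$.

The Lipschitz bound on $\log V$ gives $V=(1+O(l))A(\vec\gamma)$ on $\tilde\gamma$. In front of $\tilde\gamma$, the function $V$ is a solution. The maximum principle, with the barrier $\sinh\rho$ at infinity, gives
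\begin{equation}\label{front}
V=(1+O(l))\,A(\vec\gamma)\,k(d(\cdot,\tilde\gamma))\quad\text{in front of }\tilde\gamma .
\end{equation}

Let $P$ be the pair of pants behind $\vec\gamma$, and let $\tilde P$ be its lift just behind $\tilde\gamma$. Coorient the other boundary lines of $\tilde P$ towards $\tilde P$. Each lift of $\alpha$ behind $\tilde\gamma$ equals, or lies behind, exactly one of these lines. Apply (\ref{front}) to each line, average over $\gamma$, and unfold. The result is
\begin{equation}\label{rec}
A(\vec\gamma)=\frac{2\delta_{\alpha\gamma}}{\pi l_\alpha}+(1+O(l))\sum_{\vec\gamma'\text{ ending at }P}T(\vec\gamma',\vec\gamma)\,A(\vec\gamma'),
\end{equation}
where
\[
T(\vec\gamma',\vec\gamma)=\frac1{l_\gamma}\sum_o\int_{\mathbb R}k\big(\sinh^{-1}(\sinh|o|\cosh s)\big)\,ds .
\]
Here $o$ runs over the orthogeodesics of $P$ from the boundary component given by $\vec\gamma'$ to the one given by $\vec\gamma$, and $|o|>0$ is the length of $o$.

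\emph{The coefficients.} Write $|o|=W_\gamma+W_{\gamma'}+\delta(o)$, so that $\delta(o)\ge0$. Since $3k(\rho)\sinh^2\rho\to1$ and $\int_{\mathbb R}\sech^2=2$, the integral above is $(\frac83+o(1))e^{-2|o|}$, uniformly in $o$. Since $l_\gamma e^{W_\gamma}\to2$,
\[
T(\vec\gamma',\vec\gamma)=\Big(\frac16+o(1)\Big)\,l_\gamma l_{\gamma'}^2\sum_oe^{-2\delta(o)} .
\]
The number of $o$ with $\delta(o)\le L$ is $O(e^L)$. Indeed, they correspond to disjoint simply connected lifts of $C_{\gamma'}$ in the annular cover of $\gamma$. Each of these contains a unit ball inside $\{|\rho|\le W_\gamma+L+2\}$, and this region has area $O(e^L)$. So the tail of the sum beyond $L$ is $O(e^{-L})$, uniformly along the sequence. In particular, $T=O(l^3)$.

The pair of pants $P$ converges geometrically to the thrice-punctured sphere $\mathbb H/\Gamma(2)$, and the collar boundaries converge to horocycles of length $1$. By the tail bound, the sum converges to the corresponding sum over common perpendiculars of these horocycles.

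If $\gamma'\ne\gamma$, the two cusps are distinct, and by symmetry we may take them to be $\infty$ and $0$. The first horocycle lifts to $\im z=2$. The lifts of the second are based at the reduced fractions $u/q$ with $u$ even and $q>0$ odd, and have Euclidean diameter $1/(2q^2)$. For such a lift $e^\delta=4q^2$. Modulo $z\mapsto z+2$ there are $\varphi(q)$ of them, where $\varphi$ is Euler's function. The limit of the sum is therefore
\[
\frac1{16}\sum_{q\text{ odd}}\frac{\varphi(q)}{q^4}=\frac1{16}\cdot\frac{(1-2^{-3})\zeta(3)}{(1-2^{-4})\zeta(4)}=\frac{21\zeta(3)}{4\pi^4}=6\kappa .
\]
Thus $T(\vec\gamma',\vec\gamma)=(\kappa+o(1))\,l_\gamma l_{\gamma'}^2$ when $\gamma'\ne\gamma$.

\emph{Induction.} By Proposition \ref{green} and (\ref{w}), $A(\vec\gamma)\le G_{\alpha\gamma}\lesssim l^{3p(\alpha,\gamma)-1}$. So (\ref{rec}) gives $A(\vec\alpha)=2/(\pi l_\alpha)+O(l^2)$ for both orientations of $\alpha$.

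Let $p(\alpha,\gamma)=j\ge1$. In (\ref{rec}), the terms with $p(\alpha,\gamma')\ge j$ contribute $O(l^{3j+2})$. All other terms have $p(\alpha,\gamma')=j-1$, and hence $\gamma'\ne\gamma$. By induction on $j$,
\[
A(\vec\gamma)=\frac2\pi\,\kappa^j\,l_\alpha l_\gamma\sum\prod_{0<i<j}l_{\gamma_i}^3+o(l^{3j-1}),
\]
summed over the chains of length $j$ from $\alpha$ that end with $\vec\gamma$. Finally, $G_{\alpha\beta}$ is the sum of $A(\vec\beta)$ over the two orientations of $\beta$.
\end{proof}

\subsection{Curvature Bounds}

It remains to find the pants decompositions in which two curves are farthest apart.

\begin{lem}\label{graphs}
We always have $p(\alpha,\beta)\le m$, and equality holds for some $\PP$, $\alpha$, $\beta$. Whenever equality holds, there are exactly $2^g$ chains of length $m$ from $\alpha$ to $\beta$, and every curve of $\PP$ lies on one of them.
\end{lem}
\begin{proof}
The dual graph is connected, has valence at most $3$, and has first Betti number $g$. A shortest chain traverses $p$ distinct vertices $P_1,\dots,P_p$ and uses $p+1$ distinct edges. So $p\le m$. Suppose that $p=m$.

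If $g\ge2$, then $m=\chi$ and the $P_i$ are all the vertices. By minimality, $\alpha$ is a loop at $P_1$, $\beta$ is a loop at $P_m$, and no edge joins $P_i$ to $P_j$ with $j\ge i+2$. The valence bound excludes further loops and triple edges. So the remaining edges double exactly $g-2$ of the edges of the path. Each loop has two orientations, and there are $2\cdot2\cdot2^{g-2}$ chains, which together use every edge. Such a graph exists: of the $2(g-2)+n$ interior vertices, take $g-2$ doubly joined pairs, and give each of the others a cusp.

If $g\le1$, then $m+1=3g-3+n$ and the chain uses every edge. For $g=0$ the graph is a path, and there is one chain. For $g=1$ there is exactly one further vertex $Q$. By minimality, $\vec\gamma_0$ starts at $P_1$ or $Q$, and $\vec\gamma_m$ ends at $P_m$ or $Q$. At least one of the two edges meets $Q$. If only one does, the other is a loop, and there are two chains. If both do, then $m=1$, and there are again two chains, through $P_1$ and through $Q$. Equality is realized by a path for $g=0$, and by a path with a loop at one end for $g=1$.
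\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{w}) and Lemma \ref{graphs}, $w_{\alpha\beta}\gtrsim\sys(\Sigma)^{3m-1}$ for $\alpha\ne\beta$. The first assertion now follows from Corollary \ref{sup}.

Let $S(l)$ be the infimum of $-K$ over the surfaces with $\sys(\Sigma)\ge l$, and put $c_*=\frac9{2\pi}2^g\kappa^m$. Choose $\PP$ realizing equality in Lemma \ref{graphs}, and give all its curves length $l$. For small $l$, the collar lemma shows that the systole is $l$. Propositions \ref{flattest} and \ref{transfer} give
\[
S(l)\le(1+o(1))\,\frac94\cdot\frac2\pi\,2^g\kappa^m\,l^{3m-1}=(c_*+o(1))\,l^{3m-1}.
\]

Conversely, take any sequence $l\to0$, together with surfaces of systole at least $l$ and planes with $-K\le(1+o(1))S(l)$. Choose Bers decompositions $\PP$. After passing to a subsequence, the dual graph is fixed, and by Corollary \ref{sup} there is a fixed pair $\alpha\ne\beta$ with $w_{\alpha\beta}\lesssim l^{3m-1}$. For each shortest chain from $\alpha$ to $\beta$, of length $p$, (\ref{w}) gives
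\[
l^{3p-1}\le l_\alpha l_\beta\prod_{0<i<p}l_{\gamma_i}^3\lesssim l^{3m-1}.
\]
Hence $p=m$, and every curve on such a chain has length $O(l)$. By Lemma \ref{graphs}, all curves of $\PP$ satisfy $l\le l_\gamma\lesssim l$, so Propositions \ref{flattest} and \ref{transfer} apply.

A pair $\alpha'\ne\beta'$ with $p(\alpha',\beta')<m$ has $G_{\alpha'\beta'}\gtrsim l^{3m-4}$. A pair with $p(\alpha',\beta')=m$ is joined by $2^g$ shortest chains, so
\[
G_{\alpha'\beta'}\ge(1-o(1))\,\frac2\pi\,2^g\kappa^m\,l^{3m-1}.
\]
Therefore $S(l)\ge(c_*-o(1))\,l^{3m-1}$ along the subsequence. Since the original sequence was arbitrary, $S(l)/l^{3m-1}\to c_*$.
\end{proof}

\end{document}
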